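\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\en}{\mathfrak{e}}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Finite flux and finite Morse index]{Finite flux characterizes finite Morse index for the Allen-Cahn equation in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an entire solution of the Allen-Cahn equation in $\R^3$ has finite Morse index if and only if the flux of its stress-energy tensor across one plane is finite. No symmetry and no energy bound are assumed. It follows that the index is finite whenever the zero set lies on one side of a logarithmic graph, or has finitely many regular ends growing more slowly than every power. An axially symmetric solution has finite index if and only if its energy grows at most quadratically.
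\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with solutions $u:\R^3\to(-1,1)$ of
\begin{equation}\label{AC}
\Delta u=W'(u),\qquad W(u)=\tfrac14(1-u^2)^2 .
\end{equation}
These are all the bounded entire solutions except $\pm1$. The heteroclinic solution is $g(t)=\tanh(t/\sqrt2)$, with energy $\sigma_0=\int_{-1}^1\sqrt{2W}$.

We write $X=(x,z)\in\R^2\times\R$ and $r=|x|$. Discs in $\R^2$ are denoted by $D_R(x)$ and balls in $\R^3$ by $B_R(X)$. The center is omitted when it is the origin.

\begin{defi}
\begin{itemize}
\item The Morse index of $u$ is the supremum of the dimensions of the subspaces of $C_0^\infty(\R^3)$ on which
\[\mathcal Q(\varphi):=\int\left[|\nabla\varphi|^2+W''(u)\varphi^2\right]\]
is negative definite. We call $u$ stable in $\Omega$ if $\mathcal Q\ge0$ on $C_0^\infty(\Omega)$.
\item The flux of $u$ across a plane $\Pi$ with unit normal $\nu$ is
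\[\F(\Pi):=\int_\Pi\left[\tfrac12|\nabla u|^2+W(u)-(\partial_\nu u)^2\right]\in[0,+\infty].\]
The integrand is nonnegative by Modica's inequality \cite{M1}.
\end{itemize}
\end{defi}

\begin{defi}
A solution has finitely many regular ends if, outside a compact set, $\{u=0\}$ is the union of $N\ge1$ graphs
\[\{z=f_\alpha(x),\ r>R_0\},\qquad f_1<\dots<f_N,\]
of class $C^1$, with $|\nabla f_\alpha|\to0$ and $f_{\alpha+1}-f_\alpha\to+\infty$ as $r\to+\infty$.
\end{defi}

A complete two-sided minimal surface in $\R^3$ has finite index exactly when its total curvature is finite (Fischer-Colbrie \cite{FC}). For the Allen-Cahn equation in the plane, finite index is equivalent to having finitely many ends, by Kowalczyk-Liu-Pacard \cite{KLP} and Wang-Wei \cite{WW1}.

In $\R^3$ one direction is now understood. Gui-Wang-Wei \cite{GWW} showed that axially symmetric solutions of finite index have finitely many ends and quadratic energy growth. Florit-Simon \cite{FS} described the ends without symmetry, assuming this energy growth. After the classification of stable solutions \cite{CFFFS,LLWWWW}, the energy growth was proved by Liu-Wang-Wei-Wu \cite{LWWW} and Hu \cite{Hu}. We will use these results in the following form.

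\begin{thm}[{\cite[Theorem 1.1]{LWWW}, \cite[Theorem 1.1]{Hu}, \cite[Theorem 1.4]{FS}}]\label{known}
If $u$ has finite Morse index then, after a rotation, its zero set outside a compact set is a finite union of graphs $z=b_\alpha+c_\alpha\log r+o(1)$.
\end{thm}

To our knowledge there has been no general criterion in the other direction. Finiteness of the index has been verified for solutions obtained by gluing, as in \cite{dPKW}, where the linearized operator is known very accurately. The main result of this paper gives such a criterion.

\begin{thm}\label{main}
For a solution of \eqref{AC} the following are equivalent.
\begin{itemize}
\item[(i)] $u$ has finite Morse index.
\item[(ii)] The flux of $u$ across some plane is finite.
\item[(iii)] After a rotation, there exist $\lambda>\sqrt2$, $\Lambda>0$ and sequences $R_k\to+\infty$, $|a_k|\le\Lambda\log R_k$, such that
\[u\ne0\quad\mbox{in } D_{R_k}\times(a_k,\,a_k+\lambda\log R_k).\]
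\item[(iv)] After a rotation, $u$ has finitely many regular ends, and $f_\alpha=O(r^\varepsilon)$ for every $\alpha$ and every $\varepsilon>0$.
\end{itemize}
\end{thm}

The implication (i)$\Rightarrow$(iii) is immediate from Theorem \ref{known}. What we prove is that each of (ii), (iii) and (iv) implies all the other conditions. Condition (ii) involves a single plane, and (iii) a single gap in the zero set at a sequence of scales. Neither presupposes anything about the energy, the number of sheets or their topology. A special case is

\begin{coro}
If $\{u=0\}\subset\{z\le\Lambda\log(2+r)\}$ for some $\Lambda$, then $u$ has finite Morse index.
\end{coro}

The analogue of (ii)$\Rightarrow$(i) for minimal surfaces is false, since Riemann's examples have finite flux and infinitely many ends. The dimension also matters. In $\R^4,\dots,\R^{10}$ there are solutions of infinite index with two ends of logarithmic growth, see \cite{AdPW,GWW}.

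The flux also controls the ends quantitatively.

\begin{thm}\label{structure}
Suppose $\F:=\F(\{z=0\})<+\infty$. Then $u$ is stable outside a compact set and has finitely many regular ends. They satisfy $f_\alpha=(c_\alpha+o(1))\log r$, where
\[c_{\alpha+1}-c_\alpha>\sqrt2,\qquad\sum_\alpha c_\alpha=0,\qquad \F=\pi\sigma_0\sum_\alpha|c_\alpha| .\]
Consequently, either $u=\pm g(z-t)$ for some $t$, or $N\geq2$ and $\F>\sqrt2\,\pi\sigma_0\lfloor N^2/4\rfloor$.
\end{thm}

If the zero set lies in $\{z\le0\}$, then all $c_\alpha\le0$ and hence $\F=0$. This recovers the half-space theorem of \cite{HLSWW} in $\R^3$, now known in all dimensions \cite{Lee}.

Under axial symmetry no bound on the height is needed, and the energy estimate of \cite{GWW} has an exact converse.

\begin{thm}\label{axial}
A solution of \eqref{AC} of the form $u=u(r,z)$ has finite Morse index if and only if $\int_{B_R}[\frac12|\nabla u|^2+W(u)]\le CR^2$ for all $R>0$.
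\end{thm}

The symmetry cannot be dropped. The planar saddle solution, regarded as a function on $\R^3$, has quadratic energy growth and infinite index. We leave open the following.

\medskip
\noindent{\bf Question:} Is the index finite whenever $|z|\le C_\varepsilon(1+r)^\varepsilon$ on $\{u=0\}$ for every $\varepsilon>0$, without assuming that the ends are regular?
\medskip

The reduction to a Toda system in \cite{WW1,WW2,GWW,FS} starts from curvature estimates supplied by stability. Here stability is the conclusion, so we argue from the stress-energy tensor, which is nonnegative and divergence free. The main point is that a neck at distance $R$ from the axis sends a definite flux through all horizontal planes in a range of heights of order $\log R$. A monotonicity identity shows that this is impossible for large $R$. We then separate the ends along the surfaces $\{u_z=0\}$, across which the vertical force has an exact sign.

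Section \ref{sec flux} studies the flux and proves (iii)$\Rightarrow$(ii). Section \ref{sec geometry} shows that finite flux forces regular ends, and Section \ref{sec Toda} derives the equations for their interaction. Theorems \ref{structure}, \ref{main} and \ref{axial} are proved in Sections \ref{sec stable}, \ref{sec slow} and \ref{sec axial}.

\section{The flux across a plane}\label{sec flux}

The constants $C,c>0$ may depend on $u$. Put
\[\en:=\tfrac12|\nabla u|^2+W(u),\qquad v:=1-u^2,\qquad s:=g^{-1}(u),\qquad \Lin:=\Delta-W''(u).\]
From Modica's inequality $|\nabla u|^2\le2W(u)=v^2/2$ and direct computation,
\begin{gather}
|\nabla u|^2\le\en\le v^2/2,\qquad|\nabla s|\le1,\qquad e^{-\sqrt2|s|}\le v\le4e^{-\sqrt2|s|},\label{basic}\\
|\nabla v|^2\le2v^2,\qquad2v-3v^2\le\Delta v\le2v-2v^2,\qquad W''(u)=2-3v.\label{v}
\end{gather}
In particular the values of $v$ on a unit ball are comparable. By interior estimates, every derivative of $u$ is $O(v)$.

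Let $d$ be the distance to $\{u=0\}$. Then $v\to0$ uniformly as $d\to+\infty$, see \cite[Section 3]{BCN}. By \eqref{v} and comparison with radial functions,
\begin{equation}\label{decay}
v\le C_\mu e^{-\mu d}\qquad\mbox{for every }0<\mu<\sqrt2 .
\end{equation}
By \cite{M2}, $\Theta(X,\rho):=(\pi\rho^2)^{-1}\int_{B_\rho(X)}\en$ is nondecreasing in $\rho$. Its limit $\Theta\in(0,+\infty]$ does not depend on $X$. If $u(X)=0$, then $\Theta(X,1)\ge c_0>0$.

The stress-energy tensor $T:=\en I-\nabla u\otimes\nabla u$ is divergence free, and $0\le T\le\en I$. Its vertical component $\tau:=\en-u_z^2$ satisfies
\begin{equation}\label{tau}
|\nabla_xu|^2\le\tau\le2W-u_z^2\le2\tau,\qquad\partial_z\tau=\dv_x(u_z\nabla_xu).
\end{equation}
Therefore
\begin{equation}\label{sz}
1-s_z^2=2(2W-u_z^2)/v^2\le4\tau/v^2 .
\end{equation}
For a compactly supported Lipschitz function $\eta(x)$ we set
\[\F_\eta(h):=\int_{\R^2}\tau(x,h)\eta^2dx,\qquad\mbox{and also}\qquad\bar\tau(x):=(1+r)^{-4}+\int_\R\tau\,dz .\]
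The term $(1+r)^{-4}$ only serves to absorb small errors. Let $\eta_{\rho,R}$ equal $1$ in $D_\rho$, vanish outside $D_R$, and be affine in $\log r$ in between. Thus $\int|\nabla\eta_{\rho,R}|^2=2\pi/\log(R/\rho)$.

We begin with a quantitative form of the Hamiltonian identity of Gui \cite{Gui}.

\begin{lem}\label{lem vertical}
For $h<h'$,
\begin{equation}\label{vertical}
\Big|\sqrt{\F_\eta(h')}-\sqrt{\F_\eta(h)}\Big|^2\le(h'-h)\int_{\R^2\times(h,h')}\en|\nabla\eta|^2 .
\end{equation}
Moreover, $\F(\{z=h\})\in[0,+\infty]$ is independent of $h$.
\end{lem}
\begin{proof}
By \eqref{tau}, $\F_\eta'=-2\int\eta u_z\nabla_xu\cdot\nabla\eta\,dx$. Hence $|\F_\eta'|\le2\F_\eta^{1/2}(\int\en|\nabla\eta|^2dx)^{1/2}$, and integration gives \eqref{vertical}. For the last assertion take $\eta=\eta_{\rho,R}$, use $\en\le C$, and let first $R$ and then $\rho$ tend to infinity.
\end{proof}

Next we show that layers must be logarithmically sparse where the flux is not too large.

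\begin{lem}\label{lem sparse}
Let $\rho$ be large and let $I$ be an interval of length $H\ge1$. If $\int_{D_\rho}\tau(x,h)dx\le M$ for all $h\in I$, then
\[\rho^{-2}\int_{D_\rho\times I}\en\le C\Big(1+\frac H{\log\rho}+\frac{H^2M}\rho\Big).\]
\end{lem}
\begin{proof}
Put $\varepsilon=\rho^{-1/2}$ and $L=|\log\varepsilon|/4$, and fix $x$. If $\tau>\varepsilon$ somewhere on $\{x\}\times I$, then $\int_I\tau\,dz\ge c\varepsilon^2$ because $\tau$ is Lipschitz. In this case $\int_I\en\,dz\le CH\le CH\rho\int_I\tau\,dz$.

Otherwise \eqref{basic} and \eqref{sz} give $1/2\le s_z^2\le1$ wherever $|s|\le L$. Each component of $\{z\in I:|s|<L\}$ then contributes at most $C$ to $\int_I\en\,dz$, and all but two of them have length at least $2L$. On the rest of $I$ we have $\en\le Ce^{-2\sqrt2L}\le C/L$. So in this case $\int_I\en\,dz\le C(1+H/L)$. Now integrate over $D_\rho$.
\end{proof}

\begin{prop}\label{gap to flux}
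If (iii) of Theorem \ref{main} holds, then $\F(\{z=0\})<+\infty$.
\end{prop}
\begin{proof}
Write $R=R_k$, $\ell=\log R$, $b=a_k+\lambda\ell/2$ and $I=\{|z|\le(\Lambda+\lambda)\ell\}$. By \eqref{decay} with $\mu=2/\lambda$, we have $\tau\le CR^{-2}$ on $D_{R/2}\times\{b\}$. Thus $\F_\eta(b)\le C$ for both of the cutoffs below.

First use \eqref{vertical} with $\eta=\eta_{R^{1/2},R/2}$ and $\en\le C$. This gives $\F_\eta(h)\le C\ell$ for $h\in I$. By Lemma \ref{lem sparse},
\[\int_{D_\rho\times I}\en\le C\rho^2\qquad\mbox{for }R^{1/4}\le\rho\le R^{1/2}.\]
Next take $\eta=\eta_{R^{1/4},R^{1/2}}$. Summing over dyadic annuli, $\int_{\R^2\times I}\en|\nabla\eta|^2\le C/\ell$. A second use of \eqref{vertical} gives $\F_\eta(0)\le C$. Let $k\to+\infty$.
\end{proof}

\section{Geometry of the zero set}\label{sec geometry}

Except in Lemma \ref{lem graphs}, we assume in this section that $\F=\F(\{z=0\})<+\infty$. By Lemma \ref{lem vertical}, $\tau$ has integral $\F$ over every horizontal plane.

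The first lemma says that energy present in a horizontal slab stays in it up to exponentially large distances. Given $X_0=(x_0,z_0)$ and $H\ge2$, let $\psi(z)$ equal $1$ for $|z-z_0|\le H$, vanish for $|z-z_0|\ge2H$, and be affine in between. Define
\[\theta(\rho):=\frac1{\pi\rho^2}\int_{D_\rho(x_0)\times\R}\psi^2\en,\qquad\mbox{so that}\quad\theta(H)\ge\Theta(X_0,H).\]

\begin{lem}\label{lem horizontal}
Let $H\le\rho_0\le R$ and $M=\max_{[\rho_0,R]}\theta$. Then
\[\theta(R)\ge\theta(\rho_0)-C/H-C\left(M\log R/H\right)^{1/2}.\]
\end{lem}
\begin{proof}
Assume $x_0=0$. The divergence theorem for $T$ applied to the field $\psi^2(x,0)$ gives
\[\pi\rho^3\theta'(\rho)=\rho\int_{\partial D_\rho\times\R}\psi^2u_r^2-\int_{D_\rho\times\R}\left(\psi^2|\nabla_xu|^2+2\psi\psi'ru_ru_z\right).\]
Drop the first term, use $|\nabla_xu|^2\le\tau$ and $u_z^2\le\en$, and integrate in $\rho$. We get
\[\theta(\rho_0)-\theta(R)\le\frac{CH\F}{\rho_0^2}+C\Big(\int\psi'^2\tau\Big)^{1/2}\Big(\int_{D_R\times\R}\frac{\psi^2\en}{\max(r,\rho_0)^2}\Big)^{1/2}.\]
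The first integral equals $2\F/H$ and the second is at most $CM\log R$.
\end{proof}

\begin{prop}\label{confinement}
We have $\Theta<+\infty$, and $\{u=0\}\subset\{|z|\le K\log(2+r)\}$ for some $K$.
\end{prop}
\begin{proof}
{\bf Step 1.} Take $X_0=0$, $H$ large and $R=e^H$. Let $\rho_0$ be a point where $\theta$ attains its maximum $M$ over $[H,R]$. Lemma \ref{lem sparse} gives $\theta(R)\le C$, so $M\le C+C\sqrt M$ by Lemma \ref{lem horizontal}. Hence $\Theta(0,H)\le M\le C$.

{\bf Step 2.} Suppose $u(X_k)=0$ with $|z_k|/\log(2+|x_k|)\to+\infty$. Let $H=|z_k|/4$ and $R=(H+|x_k|)^2$, so that $H\to+\infty$ and $\log R=o(H)$. Let $\theta_0$ and $\theta_k$ be the functions $\theta$ with centers $0$ and $X_k$. Both are at most $5\Theta$ on $[H,R]$. Lemma \ref{lem horizontal} with $\rho_0=H$ yields
\[\theta_0(R)\ge\Theta-o(1),\qquad\theta_k(R)\ge c_0-o(1).\]
The two regions of integration are disjoint and lie in $B_{(1+o(1))R}$. Thus $\theta_0(R)+\theta_k(R)\le\Theta+o(1)$, a contradiction.
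\end{proof}

After increasing $K$, \eqref{decay} gives
\begin{equation}\label{tail}
\en\le C(1+r)^{-10}e^{-c|z|}\qquad\mbox{for }|z|\ge K\log(2+r).
\end{equation}
In the remaining region we integrate $\tau$ plane by plane, and estimate $\en$ by a covering with balls of radius $\rho$. For $R\ge2$, $|x_0|\le R$ and $1\le\rho\le R$ this gives
\begin{equation}\label{bounds}
\int_{D_R}\bar\tau\le C\log R,\qquad\int_{D_\rho(x_0)\times\R}\en\le C(\rho^2+\rho\log R).
\end{equation}

On annuli the first bound can be improved. The test function below is in the spirit of the universal superharmonic functions of \cite{CKMR}.

\begin{lem}\label{lem excess}
As $R\to+\infty$, $\int_{D_{4R}\setminus D_{R/4}}\bar\tau=o(\log R)$.
\end{lem}
\begin{proof}
For $r\ge e$ put $\ell=\log r$, $\zeta=z/\ell$, $U=z^2/(2\ell)$ and $Y=\partial_z-\zeta\nabla\ell$. Then
\[\nabla U=\zeta\partial_z-\tfrac12\zeta^2\nabla\ell,\qquad\nabla^2U=\ell^{-1}Y\otimes Y-\tfrac12\zeta^2\nabla^2\ell .\]
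Since $\ell$ is harmonic, $|T:\nabla^2\ell|\le|\nabla_xu|^2/r^2\le\tau/r^2$. Let $\chi(\ell)$ be piecewise affine, equal to $1$ on $[2,L]$ and to $0$ outside $[1,2L]$. Testing $\dv T=0$ with $\chi\nabla U$ gives
\[\int\chi\frac{T(Y,Y)}\ell\le\int\chi\zeta^2\frac\tau{r^2}+\int|\chi'|\Big(|\zeta|\frac{\sqrt{\en\tau}}r+\zeta^2\frac{\en}{r^2}\Big).\]
By \eqref{tail}, the region $|z|\ge K\log(2+r)$ contributes a bounded amount. Elsewhere $\zeta$ is bounded. By \eqref{bounds}, $\tau/r^2$ is integrable on $\{r\geq e\}$, while $\tau$ and $\en/r^2$ have integrals at most $CL$ over $\{L<\ell<2L\}$, where $|\chi'|=1/L$. So the right hand side is bounded independently of $L$.

As $T\ge0$, it follows that $T(Y,Y)/\log r$ is integrable on $\{r\ge e^2\}$. Finally $\tau=T(\partial_z,\partial_z)\le2T(Y,Y)+2\zeta^2\en/r^2$, and the last term has bounded integral over $\{R/4<r<4R\}$.
\end{proof}

We can now exclude necks and collisions of layers far from the axis.

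\begin{prop}\label{no necks}
We have
\begin{equation}\label{flat}
\sup_z\tau(x,z)\to0\qquad\mbox{as }|x|\to+\infty .
\end{equation}
\end{prop}
\begin{proof}
Let $R=|x_0|$ be large, $z_0\in\R$, $\eta=\eta_{1,R/2}(\cdot-x_0)$ and $\phi=\F_\eta(z_0)$. By \eqref{bounds} and summation over dyadic annuli, $\int_{\R^3}\en|\nabla\eta|^2\le C/\log R$. Then \eqref{vertical} shows that $\F_\eta(h)\ge\phi/4$ whenever $|h-z_0|\le c\phi\log R$. Integrating in $h$ and using Lemma \ref{lem excess},
\[c\phi^2\log R\le\int_{D_{R/2}(x_0)}\bar\tau=o(\log R).\]
Thus $\phi\to0$ uniformly in $z_0$. Since $\tau$ is nonnegative and Lipschitz, $\tau(x_0,z_0)^3\le C\phi$.
\end{proof}

\begin{lem}\label{lem graphs}
Any solution which satisfies \eqref{flat}, and whose zero set lies in $\{|z|\le C(1+r)\}$, has finitely many regular ends.
\end{lem}
\begin{proof}
Given $L$, \eqref{sz} shows that $s_z^2\ge1/2$ on $\{|s|\le L\}$ once $r$ is large. So the zeros of $u$ on a distant vertical line are simple and at least $2L$ apart. The zero set is therefore a finite covering of $\{r>R_0\}$. Its sheets are ordered by height, so they are graphs, and $|\nabla f_\alpha|=|\nabla_xu|/|u_z|\le C\sqrt\tau\to0$. If there were no sheets, the energy would be finite by \eqref{decay}, contradicting $\Theta>0$.
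\end{proof}

\begin{coro}\label{oscillation}
A solution with $\F<+\infty$ has finitely many regular ends, and $|f_\alpha|\le C\log r$. The oscillation of $f_\alpha$ on $A=D_{2R}\setminus D_{R/2}$ is $o(\log R)$.
\end{coro}
\begin{proof}
Only the last statement remains. Since $\Lin\nabla_xu=0$, interior estimates give $|\nabla f_\alpha(x)|^2\le C\int_{D_1(x)}\bar\tau$. Hence $\int_A|\nabla f_\alpha|^2=o(\log R)$. For $x\in A$, the difference between $f_\alpha(x)$ and its mean on $A$ is at most
\[C\int_A\frac{|\nabla f_\alpha(x')|}{|x-x'|}dx'\le C+C(\log R)^{1/2}\|\nabla f_\alpha\|_{L^2(A)}=o(\log R).\qedhere\]
\end{proof}

\section{A system of Toda type}\label{sec Toda}

Here we assume only that $u$ has finitely many regular ends and satisfies \eqref{flat}. Then $f_\alpha=o(r)$, and \eqref{decay} gives
\begin{equation}\label{layers}
v\le C\sum_\alpha e^{-c|z-f_\alpha|}\quad\mbox{for large }r,\qquad v\le Ce^{-c|X|}\quad\mbox{for }|z|\ge r/4 .
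\end{equation}
In particular the vertical integrals below converge and may be differentiated. In the opposite direction, \eqref{basic} gives
\begin{equation}\label{lower}
v\ge e^{-\sqrt2|z-f_\alpha|}\qquad\mbox{for every }\alpha .
\end{equation}

\subsection{The nodal set of $u_z$}

\begin{lem}\label{lem nodal}
For large $r$ the following hold.
\begin{itemize}
\item[(a)] $v_{zz}\ge v$ wherever $|z|\le r/3$ and $v\le1/4$.
\item[(b)] The zeros of $u_z$ in $\{|z|\le r/4\}$ form exactly $N-1$ smooth graphs $z=h_j(x)$, where $f_j<h_j<f_{j+1}$ and $|\nabla h_j|\to0$. The minimum of $v(x,\cdot)$ on $[f_j,f_{j+1}]$ is attained at $h_j$.
\end{itemize}
\end{lem}
\begin{proof}
(a) In $\{v<1/4\}$ we have $W''(u)>1$, and \eqref{v} gives
\begin{equation}\label{barrier}
\Lin(v-v^2)\le-v^2+3v^3<0,\qquad\Lin e^{-r}\le0 .
\end{equation}
Given $\varepsilon>0$, by \eqref{flat} there is $R_1$ such that $|\nabla_xu|\le\varepsilon(v-v^2)$ on $\{v=1/4,\ r\ge R_1\}$. Apply the maximum principle for bounded functions to the horizontal derivatives of $u$. It gives
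\[|\nabla_xu|\le\varepsilon v+Ce^{R_1-r}\qquad\mbox{in }\{v<1/4,\ r>R_1\}.\]
For $|z|\le r/2$ and large $r$, \eqref{lower} gives $v\ge e^{-4r/5}$. Together with \eqref{flat}, this shows that $|\nabla_xu|=o(v)$ there. By interior estimates $|\nabla\nabla_xu|=o(v)$ for $|z|\le r/3$. Therefore $v_{zz}=\Delta v+o(v)\ge(2-3v+o(1))v$.

(b) At a zero of $u_z$ we have $v^2\le4\tau$, so $v<1/4$. By (a), every such point with $|z|\le r/3$ is a nondegenerate local minimum of $v(x,\cdot)$. Hence there is exactly one in each interval $(f_j,f_{j+1})$. It depends smoothly on $x$, and $|\nabla h_j|=|\nabla_xu_z|/|u_{zz}|=o(1)$.

If there were one at $z_*\in(f_N,r/4]$, then $v$ would increase on $[z_*,r/3]$. By \eqref{lower} we would have $v(x,r/3)\ge e^{-(\sqrt2/4+o(1))r}$. This contradicts \eqref{decay}, because $d(x,r/3)=(1/3+o(1))r$. The same argument applies below $f_1$.
\end{proof}

\subsection{Balance of forces}

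Set $h_0=-\infty$ and $h_N=+\infty$. For large $r$ define
\[V_j(x):=\en(x,h_j(x))\quad(0<j<N),\qquad J_j(x):=-\int_{h_j}^{+\infty}u_z\nabla_xu\,dz\quad(0\le j\le N),\]
and put $V_0=V_N=0$. For all $x$ let
\[m(x):=\int_\R\left[\tfrac12u_z^2+W(u)\right]dz-N\sigma_0 .\]

\begin{prop}\label{Toda}
For large $r$ there are smooth functions $y_\alpha=f_\alpha+O(1)$ such that
\begin{gather}
\dv J_j=V_j,\qquad\sigma_0\nabla y_\alpha=J_{\alpha-1}-J_\alpha+O(\bar\tau),\label{system}\\
\tfrac14e^{-\sqrt2(f_{j+1}-f_j)}\le V_j\le C\bar\tau\quad(0<j<N),\qquad-C\sum_jV_j\le m\le C\bar\tau .\label{Vm}
\end{gather}
\end{prop}

Thus $\sigma_0\Delta y_\alpha=V_{\alpha-1}-V_\alpha+\dv O(\bar\tau)$, which is a weak form of the Toda system.

\begin{proof}
Since $u_z=0$ at $z=h_j$, differentiating $J_j$ produces no boundary term. So \eqref{tau} gives $\dv J_j=\tau(x,h_j)=V_j$.

The lower bound on $V_j$ follows from \eqref{lower} and $\en\ge v^2/4$. As $|u_{zz}|\le Cv$, we have $|u_z|\le v/2$ for $|z-h_j|\le c$. There $\tau\ge v^2/8\geq cV_j$ by \eqref{tau}, which gives the upper bound.

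Let $\Psi(t)=\int_0^t\sqrt{2W}$, so that $0\le\sigma_0/2-\Psi(|u|)\le Cv^2$. Let $\iota$ be the sign of $u_z$ on the graph of $f_\alpha$, and define
\[y_\alpha:=f_\alpha+\frac1{\sigma_0}\int_{h_{\alpha-1}}^{h_\alpha}\Big[\frac{\sigma_0}2\operatorname{sgn}(z-f_\alpha)-\Psi(\iota u)\Big]dz .\]
The integral is bounded by \eqref{layers}. Differentiation gives
\[\sigma_0\nabla y_\alpha=-\int_{h_{\alpha-1}}^{h_\alpha}\iota\sqrt{2W}\,\nabla_xu\,dz+O(V_{\alpha-1}+V_\alpha).\]
On the part of this interval where $|z|\le r/4$, $u_z$ has the sign $\iota$. There
\[|\iota\sqrt{2W}-u_z|\,|\nabla_xu|\le2W-u_z^2\le2\tau .\]
The other part contributes $O(e^{-cr})$. This proves \eqref{system}.

Finally,
\[m=\frac12\int_\R\big(\sqrt{2W}-|u_z|\big)^2dz+\Big(\int_\R|\partial_z\Psi(u)|\,dz-N\sigma_0\Big).\]
The first term lies between $0$ and $\int\tau\,dz$. By Lemma \ref{lem nodal}(b), the second lies between $-C\sum V_j$ and $Ce^{-cr}$.
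\end{proof}

Let $S_j(t)$ be the outward flux of $J_j$ through the circle $r=e^t$. By \eqref{system} it is nondecreasing. Clearly $S_N=0$. Also $S_0=0$, because $J_0$ is defined and divergence free in the whole plane.

\section{Stability outside a compact set: Proof of Theorem \ref{structure}}\label{sec stable}

We again assume $\F<+\infty$, so both of the previous sections apply.

\begin{prop}\label{rates}
The limits $S_j^\infty=\lim_{t\to+\infty}S_j(t)$ are finite, and
\[f_\alpha=(c_\alpha+o(1))\log r,\qquad2\pi\sigma_0c_\alpha=S_{\alpha-1}^\infty-S_\alpha^\infty .\]
Moreover $c_{j+1}-c_j>\sqrt2$, and $V_j\le Cr^{-2-2\beta}$ for some $\beta>0$.
\end{prop}

For solutions of finite index the strict inequality is due to Florit-Simon \cite{FS}. Our proof rests on the same sign structure of the Toda system.

\begin{proof}
Let $\bar y_\alpha(t)$ be the mean of $y_\alpha$ on the circle $r=e^t$. By \eqref{bounds}, $\bar\tau/r$ is integrable at infinity. Hence \eqref{system} gives
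\begin{equation}\label{ode}
2\pi\sigma_0\bar y_\alpha'=S_{\alpha-1}-S_\alpha+\epsilon_\alpha(t),\qquad\int^{+\infty}|\epsilon_\alpha|\,dt<+\infty .
\end{equation}
Sum over $\alpha>j$. Since $|\bar y_\alpha|\le Ct$ and $S_j$ is monotone, $S_j^\infty$ is finite. The expansion of $f_\alpha$ follows from \eqref{ode} and Corollary \ref{oscillation}.

It also follows that $V_j$ is integrable. By \eqref{Vm} and Jensen's inequality,
\begin{equation}\label{jensen}
\int^{+\infty}e^{2t-\sqrt2(\bar y_{j+1}-\bar y_j)}dt<+\infty ,
\end{equation}
so $c_{j+1}-c_j\ge\sqrt2$. The midpoint of $\{x\}\times[f_j,f_{j+1}]$ is at distance $(\frac12+o(1))(f_{j+1}-f_j)$ from the zero set. Thus \eqref{decay} and Lemma \ref{lem nodal}(b) give
\begin{equation}\label{Vupper}
V_j\le r^{-\sqrt2(c_{j+1}-c_j)+o(1)} .
\end{equation}

Suppose that $c_{j+1}-c_j=\sqrt2$ for $a\le j\le b$, where this range of indices is maximal. By \eqref{Vupper}, or because they vanish, $S_{a-1}$ and $S_{b+1}$ converge exponentially fast in $t$. On the other hand $S_a\le S_a^\infty$ and $S_b\le S_b^\infty$. By \eqref{ode},
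\[2\pi\sigma_0(\bar y_{b+1}-\bar y_a)'=S_a+S_b-S_{a-1}-S_{b+1}+\epsilon_{b+1}-\epsilon_a .\]
Integrating, $\bar y_{b+1}-\bar y_a\le\sqrt2(b-a+1)t+C$. So for each $t$ there is $j\in[a,b]$ with $\bar y_{j+1}-\bar y_j\le\sqrt2t+C$. This contradicts \eqref{jensen}. Hence all the inequalities are strict, and \eqref{Vupper} gives the bound on $V_j$.
\end{proof}

\begin{prop}\label{stable}
The solution $u$ is stable outside a compact set.
\end{prop}
\begin{proof}
The function $|u_z|$ solves the linearized equation away from its zeros. We modify it near them.

{\bf Step 1.} Let $Z=\{|u_z|<v/4\}$. We claim that
\begin{equation}\label{Z}
v\le C|X|^{-1-\beta}\qquad\mbox{in }Z .
\end{equation}
By \eqref{layers} we may assume that $|z|<r/4$ and $r$ is large. Then $v\le1/4$ in $Z$, by \eqref{tau} and \eqref{flat}.

Suppose $f_j<z<f_{j+1}$. As we move vertically from $h_j$ to $z$, $v$ increases, and so does $v_z^2-v^2$ by Lemma \ref{lem nodal}(a). Hence
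\[v^2-v(x,h_j)^2\le v_z^2\le4u_z^2\le v^2/4 .\]
This gives $v^2\le CV_j$, and \eqref{Z} follows. Above $f_N$ or below $f_1$ the same argument applies with $\pm r/4$ in place of $h_j$.

{\bf Step 2.} Take a smooth positive function $\chi$ with $\chi(t)=|t|$ for $|t|\ge1/4$, and put $\omega_0=v\chi(u_z/v)$. Then $\Lin\omega_0=0$ outside $Z$. In $Z$ we have $|\Lin\omega_0|\le Cv$, since all derivatives of $u$ are $O(v)$.

Fix $a$ with $1/(1+\beta)<a<1$, and define
\[\kappa:=|X|^{-2-\beta}v^{-a},\qquad\omega:=\omega_0+\kappa,\qquad\delta:=(1-a^2)/6 .\]
By \eqref{v},
\[\Lin\kappa\le\left(2a^2-2+6v+C|X|^{-1}\right)\kappa .\]
By \eqref{Z}, in $Z$ we have $v/\kappa\le C|X|^{1-a(1+\beta)}\to0$. Therefore, for large $|X|$,
\begin{equation}\label{super}
\Lin\omega\le0\quad\mbox{in }\{v\le\delta\},\qquad\omega\Lin\omega\le C|X|^{-2-\beta}\quad\mbox{in }\{v>\delta\}.
\end{equation}

{\bf Step 3.} By \eqref{layers} there is $L$ such that, outside a large ball, $\{v>\delta\}$ lies in the disjoint strips $\Sigma_\alpha=\{|z-f_\alpha|<L\}$. On these strips $\omega\ge c$ by \eqref{lower}. Let $\varphi$ be supported outside $B_R$ and write $\varphi=\omega\psi$. By \eqref{super},
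\[\mathcal Q(\varphi)=\int\left[\omega^2|\nabla\psi|^2-(\omega\Lin\omega)\psi^2\right]\ge\sum_\alpha\int_{\Sigma_\alpha}\left[c|\nabla\psi|^2-Cr^{-2-\beta}\psi^2\right].\]
In the bi-Lipschitz coordinates $(x,z-f_\alpha(x))$, apply on each horizontal slice Hardy's inequality
\[\int_{\R^2}|\nabla\psi|^2\ge\frac14\int_{\R^2}\frac{\psi^2}{r^2\log^2r},\qquad\psi\in C_0^1(\{r>1\}).\]
It follows that $\mathcal Q(\varphi)\ge0$ if $R$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Since $S_0=S_N=0$, we have $\sum c_\alpha=0$. It remains to compute $\F$.

Let $j$ be the largest index with $c_j\le0$, so that $S_j^\infty=\pi\sigma_0\sum|c_\alpha|$. Fix a small $\varepsilon>0$, with $\varepsilon<c_{j+1}$ if $j<N$. Put $h=\varepsilon\log R$, $\eta=\eta_{R,R^2}$ and $J^h=-\int_h^{+\infty}u_z\nabla_xu\,dz$. By \eqref{tau}, $\dv J^h=\tau(\cdot,h)$ in $\R^2$.

Let $R\le r\le R^2$. By Proposition \ref{rates} and \eqref{lower}, the interval between $h$ and $h_j$ stays at distance at least $c_\varepsilon\log R$ from every $f_\alpha$. Hence $|J^h-J_j|\le CR^{-\gamma}\bar\tau^{1/2}$ for some $\gamma>0$. Using \eqref{bounds}, as $R\to+\infty$,
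\[\F_\eta(h)=-\int J^h\cdot\nabla\eta^2=-\int J_j\cdot\nabla\eta^2+O(R^{-\gamma})\to S_j^\infty .\]
On the other hand $\F_\eta(0)\to\F$, and $|\F_\eta(h)^{1/2}-\F_\eta(0)^{1/2}|^2\le C\varepsilon$ by \eqref{vertical} and \eqref{bounds}. Letting $\varepsilon\to0$ gives $\F=S_j^\infty$.

If $N=1$, then $\F=0$. Thus $\tau\equiv0$, and $u=\pm g(z-t)$ by \eqref{tau} and \eqref{sz}. If $N\ge2$, then
\[\sum_\alpha|c_\alpha|\ge\sum_{\alpha\le N/2}(c_{N+1-\alpha}-c_\alpha)>\sqrt2\lfloor N^2/4\rfloor .\qedhere\]
\end{proof}

\section{Ends of slow growth: Proof of Theorem \ref{main}}\label{sec slow}

Theorem \ref{known} gives (i)$\Rightarrow$(iii), and Proposition \ref{gap to flux} gives (iii)$\Rightarrow$(ii). A Schr\"odinger operator which is nonnegative outside a compact set has finite Morse index, by Devyver \cite{D}. So Theorem \ref{structure} shows that (ii) implies (i) and (iv). We are left with (iv)$\Rightarrow$(ii).

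Assume (iv). By \eqref{decay}, a limit of translates $u(X_k+\cdot)$ with $|x_k|\to+\infty$ is either $\pm1$, or vanishes on a horizontal plane and has a strict sign on each side of it. In the second case it is $\pm g(z-t)$, by the uniqueness of bounded positive solutions in a half-space \cite{BCN}. Hence \eqref{flat} holds and Section \ref{sec Toda} applies.

The idea is to use the horizontal balance of forces to bound the square of the total interaction $\sum\int V_j$ by its first power. For solutions of finite index, the corresponding identity $\int m=-\frac{\pi\sigma_0}2\sum c_\alpha^2$ appears in \cite{Hu}. We say that an estimate holds \emph{in measure} on $A_\rho=D_{2\rho}\setminus D_\rho$ if it holds outside a set of area $o(\rho^2)$.

\medskip
{\bf Step 1.} Multiply the identity in \eqref{tau} by $z\eta^2$ and integrate. Cauchy-Schwarz gives
\begin{equation}\label{cacc}
\int_{\R^3}\tau\eta^2\le4\int_{\R^3}z^2\en|\nabla\eta|^2 .
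\end{equation}
By \eqref{layers}, $\int z^2\en\,dz\le C(1+\sum f_\alpha^2)$ for large $r$. Thus
\begin{equation}\label{small}
\int_{D_R}\bar\tau\le R^{o(1)} .
\end{equation}

{\bf Step 2.} We derive two representation formulas. Cut off $y_\alpha$ and $G_\alpha:=J_{\alpha-1}-J_\alpha$ in a fixed disc, so that they become smooth on $\R^2$. Let $\nu_\alpha=\dv G_\alpha$, which equals $V_{\alpha-1}-V_\alpha$ for large $r$, and let $E_\alpha=G_\alpha-\sigma_0\nabla y_\alpha$. Then $|\nu_\alpha|+|E_\alpha|\le C\bar\tau\le C$, and
\begin{equation}\label{newton}
\sigma_0\nabla y_\alpha(x)=\frac1{2\pi}\int\frac{x-x'}{|x-x'|^2}\nu_\alpha(x')\,dx'-\nabla\Delta^{-1}\dv E_\alpha .
\end{equation}
Indeed, both terms on the right are well defined by \eqref{small}. Their mean absolute values on $D_R$ are at most $R^{-1+o(1)}$ and $R^{-4/3+o(1)}$ respectively. For the second, use the Calder\'on-Zygmund estimate in $L^{3/2}$ on $D_{2R}$ and the size of the kernel outside. The difference of the two sides of \eqref{newton} is harmonic and its means on large discs tend to zero, so it vanishes. In particular, $G_\alpha$ equals the integral term of \eqref{newton} up to $o(1/\rho)$, in measure on $A_\rho$.

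Now let $\xi=x_1+ix_2$ and $\Phi=\int_\R(u_{x_1}-iu_{x_2})^2dz$, so that $|\Phi|+|m|\le C\bar\tau$. Integrating the horizontal components of $\dv T=0$ in $z$ gives $\partial_{\bar\xi}\Phi=2\partial_\xi m$ in $\R^2$. By the same argument,
\begin{equation}\label{beurling}
\Phi(\xi)=-\frac2\pi\,\mathrm{p.v.}\!\int\frac{m(x')}{(\xi-\xi')^2}\,dx' .
\end{equation}

{\bf Step 3.} We claim that, in measure on $A_\rho$,
\begin{equation}\label{hopf}
\sigma_0\Phi=\sum_\alpha(G_\alpha^1-iG_\alpha^2)^2+o(\rho^{-2}).
\end{equation}
Let $L=\log^2\rho$. By \eqref{small}, we have $\int_{D_{2L}(x)}\bar\tau\le\rho^{-2+o(1)}$ for $x\in A_\rho$ outside a set of area $o(\rho^2)$. Fix such an $x$. The function $q=2W-u_z^2\le2\tau$ has bounded derivatives of every order. By interpolation,
\[|\nabla_xu|^2+q+|\nabla q|\le\rho^{-2+o(1)}\qquad\mbox{in }D_L(x)\times\R .\]
In the part of this cylinder where $v<1/4$, use the supersolutions $v-v^2$ from \eqref{barrier} and $\sum_i\cosh(x_i'-x_i)$. On $\{x\}\times\R$ we obtain
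\[|\nabla_xu|\le\rho^{-1+o(1)}v+Ce^{-L/2}.\]
Recall also that $|\nabla u|\le v$ and $\int v\,dz\le C$. So the set $\{v<\rho^{-1/4}\}$ contributes at most $\rho^{-5/4+o(1)}$ to $G_\alpha$ and $\rho^{-9/4+o(1)}$ to $\Phi$.

Where $v\ge\rho^{-1/4}$, \eqref{sz} gives $1-s_z^2+|\nabla s_z|\le\rho^{-3/2+o(1)}$. This part of the line therefore consists of one interval of length $O(\log\rho)$ around each $f_\alpha$. Since $\nabla_xs+s_z\nabla f_\alpha$ vanishes at $z=f_\alpha$, on that interval
\[\nabla_xu=-u_z\nabla f_\alpha+O(\rho^{-3/2+o(1)}v),\qquad\int u_z^2dz=\sigma_0+O(\rho^{-1/4}).\]
As $|\nabla f_\alpha(x)|\le\rho^{-1+o(1)}$, we get
\begin{align*}
G_\alpha&=\sigma_0\nabla f_\alpha+O(\rho^{-5/4+o(1)}),\\
\Phi&=\sigma_0\sum_\alpha(\partial_1f_\alpha-i\partial_2f_\alpha)^2+O(\rho^{-9/4+o(1)}).
\end{align*}
This proves \eqref{hopf}.

\medskip
{\bf Step 4.} We show that each $\nu_\alpha$ is integrable. Put
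\[P(R)=1+\sum_\alpha\int_{D_R}|\nu_\alpha|,\qquad M(R)=P(R)^2+\int_{D_R}m_+ .\]
For large $r$ we have $V_j=\sum_{\alpha>j}\nu_\alpha\ge0$, and so $m_-\le C\sum|\nu_\alpha|$ by \eqref{Vm}. It follows that
\begin{equation}\label{sign}
P(R)\le C+C\sum_\alpha\Big|\int_{D_R}\nu_\alpha\Big|,\qquad\int_{D_R}m_-\le CP(R).
\end{equation}

Suppose $P$ is unbounded. We select radii in the manner of P\'olya peaks. Since $M(R)\le R^{o(1)}$, for each $\varepsilon>0$ the function $M(R)R^{-\varepsilon}$ attains its maximum over $[1,+\infty)$ at some $R=R_\varepsilon$. Write $M=M(R_\varepsilon)$. As $\varepsilon\to0$, both $R$ and $M$ tend to infinity. For $k\ge1$ we have $M(kR)-M\le(k^\varepsilon-1)M$, and hence
\begin{align*}
\int_{D_{kR}\setminus D_R}|\nu_\alpha|&\le(k^\varepsilon-1)^{1/2}M^{1/2},\\
\int_{D_{kR}\setminus D_R}|m|&\le(k^\varepsilon-1)M+C(k^\varepsilon-1)^{1/2}M^{1/2}.
\end{align*}

Take $\rho=R/\varepsilon$ and $k=2^l/\varepsilon$ with $l\ge2$. Then $k^\varepsilon-1\to0$ for each fixed $l$, and $k^\varepsilon\le C2^{l/2}$. Therefore, in measure on $A_\rho$, the complement of $D_R$ contributes $o(M^{1/2}/\rho)$ to the integral in \eqref{newton} and $o(M/\rho^2)$ to \eqref{beurling}. On $D_{4\rho}\setminus D_R$ this follows from Fubini's theorem for the first kernel and the weak $(1,1)$ estimate for the second. Outside $D_{4\rho}$ we sum over dyadic annuli.

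On $D_R$ both kernels may be replaced by their values at $x'=0$, with relative error $O(\varepsilon)$. Thus, in measure on $A_\rho$,
\[G_\alpha^1-iG_\alpha^2=\frac1{2\pi\xi}\int_{D_R}\nu_\alpha+o\Big(\frac{M^{1/2}}\rho\Big),\qquad\Phi=-\frac2{\pi\xi^2}\int_{D_R}m+o\Big(\frac M{\rho^2}\Big).\]
Substituting into \eqref{hopf},
\[\frac1{4\pi^2}\sum_\alpha\Big(\int_{D_R}\nu_\alpha\Big)^2+\frac{2\sigma_0}\pi\int_{D_R}m=o(M).\]
By \eqref{sign} the left hand side is at least $cM-CM^{1/2}$. This is a contradiction.

\medskip
{\bf Step 5.} Now \eqref{newton} gives $\int_{D_R}|\nabla y_\alpha|\le CR$. By the Sobolev-Poincar\'e inequality on dyadic discs, $\int_{D_R}y_\alpha^2\le CR^2\log^2R$. With $\eta=\eta_{R,R^2}$, \eqref{cacc} becomes $\int_\R\F_\eta(h)\,dh\le C\log R$. So $\F_\eta(h)\le C$ for some $h\in[0,\log R]$.

By \eqref{layers}, $\int_{\R^3}\en|\nabla\eta|^2\le C/\log R$. Hence $\F_\eta(0)\le C$ by \eqref{vertical}. Letting $R\to+\infty$ gives (ii), and Theorem \ref{main} is proved. \qed

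\section{The axially symmetric case: Proof of Theorem \ref{axial}}\label{sec axial}

Finite index implies the energy bound by \cite{GWW}. Conversely, let $u=u(r,z)$ and $\Theta<+\infty$. We show that the flux across $\{z=0\}$ is finite.

\begin{lem}
The solution $u$ satisfies \eqref{flat} and has finitely many regular ends.
\end{lem}
\begin{proof}
Let $R_k\to+\infty$. By Hutchinson-Tonegawa \cite[Theorem 1]{HT}, along a subsequence the diffuse varifolds of $u(R_k\,\cdot)$ converge to a multiple of a stationary integral varifold. The rescaled discrepancy $W-\frac12|\nabla u|^2$ tends to zero in $L^1_{loc}$, and the rescaled zero sets accumulate only on the support of the limit.

The limit has constant density ratios at the origin, so it is a cone. It is rotationally invariant. Away from the axis its support is therefore a locally finite union of cones $\{z=ar\}$, each of which is minimal by the constancy theorem. So the support is $\{z=0\}$. We conclude that
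\[\{u=0\}\subset\{|z|\le C+r/2\},\qquad\int_{B_R}\tau=o(R^2).\]

Suppose $\tau(r_k,z_k)\ge c$ with $r_k\to+\infty$. Then $|z_k|\le r_k$ for large $k$, by \eqref{decay}. With $\eta=\eta_{2r_k,4r_k}$, the symmetry gives $\F_\eta(z_k)\ge cr_k$. By \eqref{vertical} and the energy bound, $\F_\eta(h)\ge cr_k$ for $|h-z_k|\le cr_k$. This contradicts $\int_{B_R}\tau=o(R^2)$. Hence \eqref{flat} holds and Lemma \ref{lem graphs} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{axial}]
We use the notation of Section \ref{sec Toda}. Let
\[p(r)=\int_\R u_r^2dz,\qquad w(r)=N\sigma_0-\int_\R(\en-u_r^2)\,dz=\tfrac12p-m .\]
The radial component of $\dv T=0$ gives $rw'=-p$. By \eqref{flat} and \eqref{layers} we have $\bar\tau\to0$, so $w\to0$. Therefore, using \eqref{Vm},
\begin{equation}\label{pohozaev}
w(r)=\int_r^{+\infty}\frac{p(t)}t\,dt,\qquad(r^2w)'=-2rm\le Cr\sum_jV_j .
\end{equation}

Let $S(r)=\max_{0\le j\le N}S_j(\log r)$, which is nonnegative and nondecreasing. Integrating the second relation in \eqref{pohozaev} gives $r^2w\le C(1+S)$. By Cauchy-Schwarz $|J_j|^2\le Cp$, so $S^2\le Cr^2p$. The first relation then gives $r^2w\ge cS^2$.

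Hence $S$ and $r^2w$ are bounded, and so $r^2p(r)$ is bounded along a sequence $r\to+\infty$. Along this sequence \eqref{tau} yields
\[\int_{D_r}\tau(x,0)\,dx=-2\pi r\int_0^{+\infty}u_zu_r\,dz\le Cr\,p(r)^{1/2}\le C .\]
Thus the flux is finite, and $u$ has finite Morse index by Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AdPW} O. Agudelo, M. del Pino and J. Wei, Higher-dimensional catenoid, Liouville equation, and Allen-Cahn equation, Int. Math. Res. Not. (2016).

\bibitem{BCN} H. Berestycki, L. Caffarelli and L. Nirenberg, Monotonicity for elliptic equations in unbounded Lipschitz domains, Comm. Pure Appl. Math. 50 (1997).

\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon and J. Serra, Stable solutions of the Allen-Cahn equation in dimension three are one-dimensional, arXiv:2609.30194.

\bibitem{CKMR} P. Collin, R. Kusner, W. Meeks and H. Rosenberg, The topology, geometry and conformal structure of properly embedded minimal surfaces, J. Differential Geom. 67 (2004).

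\bibitem{dPKW} M. del Pino, M. Kowalczyk and J. Wei, Entire solutions of the Allen-Cahn equation and complete embedded minimal surfaces of finite total curvature in $\R^3$, J. Differential Geom. 93 (2013).

\bibitem{D} B. Devyver, On the finiteness of the Morse index for Schr\"odinger operators, Manuscripta Math. 139 (2012).

\bibitem{FC} D. Fischer-Colbrie, On complete minimal surfaces with finite Morse index in three-manifolds, Invent. Math. 82 (1985).

\bibitem{FS} E. Florit-Simon, Phase transitions with bounded index: Parallels to De Giorgi's conjecture, arXiv:2602.03136.

\bibitem{Gui} C. Gui, Hamiltonian identities for elliptic partial differential equations, J. Funct. Anal. 254 (2008).

\bibitem{GWW} C. Gui, K. Wang and J. Wei, Axially symmetric solutions of the Allen-Cahn equation with finite Morse index, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{HLSWW} F. Hamel, Y. Liu, P. Sicbaldi, K. Wang and J. Wei, Half-space theorems for the Allen-Cahn equation and related problems, J. Reine Angew. Math. 770 (2021).

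\bibitem{Hu} Y. Hu, Finite Morse index Allen-Cahn solutions in dimension three: nodal ends and energy asymptotics, arXiv:2612.03210.

\bibitem{HT} J. Hutchinson and Y. Tonegawa, Convergence of phase interfaces in the van der Waals-Cahn-Hilliard theory, Calc. Var. Partial Differential Equations 10 (2000).

\bibitem{KLP} M. Kowalczyk, Y. Liu and F. Pacard, The space of 4-ended solutions to the Allen-Cahn equation in the plane, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012).

\bibitem{Lee} S. Lee, A half-space theorem for the Allen-Cahn equation in all dimensions, arXiv:2610.15014.

\bibitem{LLWWWW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei and K. Wu, Stable De Giorgi conjecture of the Allen-Cahn equation in $\R^3$, arXiv:2609.21680.

\bibitem{LWWW} Y. Liu, K. Wang, J. Wei and K. Wu, Finite Morse index solutions of the Allen-Cahn equation in $\R^3$, arXiv:2609.15688.

\bibitem{M1} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, Comm. Pure Appl. Math. 38 (1985).

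\bibitem{M2} L. Modica, Monotonicity of the energy for entire solutions of semilinear elliptic equations, in: Partial Differential Equations and the Calculus of Variations, Vol. II, Birkh\"auser, 1989.

\bibitem{WW1} K. Wang and J. Wei, Finite Morse index implies finite ends, Comm. Pure Appl. Math. 72 (2019).

\bibitem{WW2} K. Wang and J. Wei, Second order estimate on transition layers, Adv. Math. 358 (2019).

\end{thebibliography}

\end{document}
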